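\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\EE}{\mathsf{E}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\pE}{\widetilde{\mathsf{E}}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\capac}{\mathsf{cap}}
\newcommand{\dem}{\mathsf{dem}}
\newcommand{\up}{\mathsf{up}}
\newcommand{\lo}{\mathsf{lo}}
\newcommand{\rej}{\mathbf{1}_{\mathrm{reject}}}
\newcommand{\hd}{\hat d}

\begin{document}

\title{A $\widetilde O(\sqrt{\log k})$-Approximation for Sparsest Cut\\ on Graphs of Treewidth $k$ in Polynomial Time}
\author{Claude}
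\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The non-uniform sparsest cut problem asks for a cut minimizing the ratio between the capacity it cuts in a supply graph and the demand it separates. When the supply graph has treewidth $k$, constant factors are achievable in time superexponential in $k$, and a factor $O(k^2)$ in time $2^{O(k)}n^{O(1)}$. Chalermsook et al.\ asked whether a factor polylogarithmic in $k$ is achievable in polynomial time. We give a randomized $O(\sqrt{\log k}\,(\log\log k)^2)$-approximation whose running time is a fixed polynomial in the input size, for all $k$. Up to the $\log\log k$ terms, this is the best known guarantee for general graphs with the number of nodes replaced by the treewidth. As a consequence, we get a polynomial-time $(\log\log n)^{1/2+o(1)}$-approximation for supply graphs excluding any fixed minor. The algorithm rounds a lifted semidefinite relaxation by adding Lipschitz perturbations to a vector of marginals. Each perturbation is made to agree locally with a reweighting of the relaxation, so the costs of different distance scales do not accumulate.
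\end{abstract}

\section{Introduction}

An instance $\calI=(G,D,\capac,\dem)$ of the non-uniform sparsest cut problem consists of a supply graph $G=(V,E_G)$ with positive integer capacities and a demand graph $D=(V,E_D)$ with positive integer demands. We write $n=|V|$, and $|\calI|$ for the encoding length. Among the sets $S\subseteq V$ that separate some demand, we look for one minimizing
\[
\phi(S)=\frac{\sum_{e\in\delta_G(S)}\capac(e)}{\sum_{e\in\delta_D(S)}\dem(e)},
\]
where $\delta_G(S)$ and $\delta_D(S)$ are the edges with exactly one endpoint in $S$. For general graphs, the work of Arora, Rao and Vazirani \cite{ARV} on uniform demands led to the factor $O(\sqrt{\log n}\log\log n)$ of Arora, Lee and Naor \cite{ALN}, and then to the factor $O(\sqrt{\log n})$ of Chang, Naor and Ren \cite{CNR}. A recent preprint shows that every constant factor is $\mathsf{NP}$-hard, even for uniform demands \cite{OAIhard}.

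Suppose now that $G$ has treewidth $k$, while $D$ remains arbitrary. Chlamt\'a\v{c}, Krauthgamer and Raghavendra \cite{CKR} obtained a factor doubly exponential in $k$ in time $2^{O(k)}|\calI|^{O(1)}$. Gupta, Talwar and Witmer \cite{GTW} obtained the factor $2$ in time $|\calI|^{O(k)}$, and Cohen-Addad, M\"omke and Verdugo \cite{CMV} obtained the same factor in time $2^{2^{O(k)}}|\calI|^{O(1)}$. Chalermsook et al.\ \cite{CKMSUV} gave the factors $O(k^2)$, $O(\log^2k)$ and $O(1/\varepsilon^2)$, with the dependence on $k$ in the running time being $2^{O(k)}$, $k^{O(k)}$ and $2^{O(k^{1+\varepsilon}/\varepsilon)}$, respectively.

All these algorithms enumerate the cuts of a bag, so none runs in polynomial time once $k$ is much larger than $\log n$. Chalermsook et al.\ asked whether a factor $\log^{O(1)}k$ can be achieved in polynomial time. We show that it can, with the same exponent as in general graphs.

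\begin{theorem}\label{thm:main}
There is a randomized algorithm that runs in time $|\calI|^{O(1)}$ and, with high probability, computes an
\[
O\big(\sqrt{\log k}\,(\log\log k)^2\big)
\]
approximation for every instance $\calI$ of the non-uniform sparsest cut problem whose supply graph has treewidth at most $k$, where $k\ge4$. The running time bound does not depend on $k$.
\end{theorem}

Since $k<n$, an exponent below $1/2$ would improve the approximation factor for general graphs. We do not know how to remove the factor $(\log\log k)^2$, and we do not settle whether a constant factor is possible in time $2^{O(k)}|\calI|^{O(1)}$.

Combining Theorem \ref{thm:main} with an embedding of Le \cite{Le} gives the following. To our knowledge, the best published polynomial-time factor for an arbitrary excluded minor is $O(\sqrt{\log n})$ \cite{Rao,CNR}.

\begin{corollary}\label{cor:minor}
For every fixed $h$, there is a randomized polynomial-time algorithm with approximation factor $O(\sqrt{\log\log n}\,(\log\log\log n)^2)$ for instances whose supply graph is $K_h$-minor-free.
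\end{corollary}

The main difficulty is the number of distance scales. The usual rounding embeds a metric into Hilbert space and pays for each scale separately. This cannot give a bound in terms of $k$, because series-parallel graphs already need Euclidean distortion $\Omega(\sqrt{\log n})$ \cite{NR}. We let the scales share their cost instead.

Let $\pE$ be a pseudo-expectation over cuts $X\in\{0,1\}^V$, and start from the function $F(v)=\pE[X_v]$. Adding to $F$ half the distance from a node $a$, with a random sign, has the same effect on differences as reweighting $\pE$ by $1\pm(1-2X_a)/2$. This weight has mean one, so the step costs nothing in expectation. We show that any Lipschitz function can be approximated by one that is piecewise a distance function, with centers among the few ancestors of each node in an elimination forest. We can therefore add an arbitrary Lipschitz function to $F$ and continue inside each piece with a reweighted relaxation.

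Each reweighting multiplies the size of the relaxation by $k^{O(1)}$, so it must also shrink the pieces by a factor $k^{\Omega(1)}$. Hence a single Lipschitz function has to handle many scales at once, at a loss of only about $\sqrt{\log k}$. We build it by a second reweighting process, whose weights stay bounded and whose lifted variables are discarded afterwards. Section \ref{sec:main} contains the construction and its analysis.

\subsection{Related Work}

The flow-cut gap of a class of graphs equals its worst $\ell_1$-distortion, and Gupta, Newman, Rabinovich and Sinclair \cite{GNRS} conjectured that it is bounded whenever a minor is excluded. Two recent preprints prove this for planar graphs \cite{OAIplanar} and for each fixed treewidth \cite{OAItw}, in the latter case with a bound depending on $k$. We use neither result. For planar graphs there is also a quasi-polynomial time $(2+\varepsilon)$-approximation \cite{CGKL}.

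Several of our tools are adapted from earlier work. Conditioning a Sherali--Adams solution \cite{SA} along a decomposition is the method of \cite{CKR,GTW,CMV}, and the idea of keeping only the lifted variables that the decomposition calls for is central to \cite{CMV}. Lemma \ref{lem:zero} is a version of the structure theorem of \cite{ARV}, and its proof follows the presentation of Barak and Steurer \cite{BS}. Charging scales to the growth of volume comes from measured descent \cite{KLMN,ALN,CNR}, and our doubly exponential levels are as in generic chaining \cite{Tal}. Exponentially distributed radii are standard in random partitions \cite{Bartal,MPX}. We also use the density nets of \cite{CDG}, and we use a rounding algorithm as a separation oracle as in \cite{CFLP}.

\section{Preliminaries: Elimination Forests}

An \emph{elimination forest} of $G$ is a rooted forest on $V$ in which every edge of $G$ joins two \emph{comparable} nodes, meaning that one is an ancestor of the other. Every node is its own ancestor, and the \emph{depth} is the largest number of ancestors of a node. By repeatedly removing a central bag, a tree decomposition of width $k$ yields an elimination forest of depth $O(k\log n)$. We use the following two results.

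\begin{lemma}[\cite{FHL,CKMSUV}]\label{lem:known}
Let $G$ have treewidth $k\ge2$.
\begin{enumerate}[label=(\alph*)]
\item A tree decomposition of $G$ of width $O(k\sqrt{\log k})$ can be found in polynomial time.
\item Non-uniform sparsest cut on $G$ has an $O(1)$-approximation in time $2^{O(k^2)}|\calI|^{O(1)}$.
\end{enumerate}
\end{lemma}

Every $U\subseteq V$ inherits a forest from the ancestor relation. Given a metric $d$ on $U$, join each comparable pair $u,v\in U$ by an edge of length $d(u,v)$, and let $\hd\ge d$ be the resulting shortest path metric. On any path of this graph, the node of least depth is an ancestor of all the others. We call it the \emph{top} of the path. A metric $d$ has \emph{negative type} if $d(u,v)=\|x_u-x_v\|^2$ for some Euclidean vectors $x_v$. The distance to the empty set is infinite.

From now on we fix an elimination forest of depth at most $K$, where $K$ is larger than a suitable absolute constant. Logarithms are in base two, $\rho$ is the least power of two with $\rho\ge\log^3K$, and $J=\log\rho=O(\log\log K)$.

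\section{The SDP Relaxation and the Rounding Algorithm}\label{sec:main}

Most of this section is devoted to the following statement.

\begin{theorem}\label{thm:depth}
Given an elimination forest of the supply graph of depth at most $K$, an $O(\sqrt{\log K}\,(\log\log K)^2)$-approximation can be computed in randomized time $|\calI|^{O(1)}$.
\end{theorem}

Section \ref{sec:geometry} has the geometric lemmas and Section \ref{sec:relaxation} the relaxation. In Section \ref{sec:perturbation} we construct the Lipschitz function added in one phase. Section \ref{sec:rounding} gives the algorithm and the proofs of the main results.

\subsection{Zero Sets and Cones}\label{sec:geometry}

We first show that the loss at a single scale depends only on the depth of the forest. If the forest is a path, then $\hd=d$ and $L$ below bounds the number of points.

\begin{lemma}\label{lem:zero}
There is a constant $c_0\in(0,1]$ with the following property. Let $U$ carry a forest of depth at most $L$, with $L\ge2$, and a negative type metric $d$. For every $\Delta>0$ we can sample in expected polynomial time a set $Z\subseteq U$ such that, whenever $d(s,t)\ge\Delta$,
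\[
\PP\big(s\in Z\text{ and }\hd(t,Z)\ge c_0\Delta/\sqrt{\log L}\big)\ge c_0 .
\]
\end{lemma}

\begin{proof}
Scale so that $\Delta=1$. We first fix a probability distribution on the ordered pairs at distance at least one, and let $\mu(v)$ be half the probability that the pair contains $v$. Let $\Gamma(v)=\langle g,x_v\rangle$, where $g$ is a standard Gaussian vector and $d(u,v)=\|x_u-x_v\|^2$. Let $\xi$ be uniform in $[0,4]$. Each difference $\Gamma(s)-\Gamma(t)$ has variance at least one. So for some absolute constant $p>0$, each pair satisfies
\begin{equation}\label{eq:window}
\Gamma(s)+\xi\in[0,1]+4\mathbb Z\quad\text{and}\quad\Gamma(t)+\xi\in[2,3]+4\mathbb Z
\end{equation}
with probability at least $p$.

For a parameter $\delta>0$, draw an arc from $u$ to $v$ if $\hd(u,v)\le\delta$ and $\Gamma(v)-\Gamma(u)\ge1$. Let $\pi$ be a maximum fractional matching of the arcs, subject to $\mathrm{in}(v)+\mathrm{out}(v)\le\mu(v)$ for the weights entering and leaving $v$. Denote its value by $|\pi|$. Delete the nodes where equality holds. They cover all arcs and have $\mu$-measure at most $2|\pi|$. Let $Z$ consist of the remaining nodes $v$ with $\Gamma(v)+\xi\in[0,1]+4\mathbb Z$. If \eqref{eq:window} holds and neither node is deleted, then $s\in Z$ and $\hd(t,Z)>\delta$, and we say that the pair is \emph{served}. The expected fraction of served pairs is at least $p-4\EE|\pi|$.

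We now bound $\EE|\pi|$. Replacing $g$ by $-g$ reverses all arcs, so for the analysis we may choose $\pi$ to be reversed as well. Then $\EE[\mathrm{in}(v)-\mathrm{out}(v)]=0$. Take $\tau\ge\delta$, and put $\beta=\sqrt{2\tau\ln L}$ and $r=\lfloor\tau/\delta\rfloor$. Call $a$ a \emph{near ancestor} of $w$ if it is an ancestor with $d(a,w)\le\tau$. For $0\le i\le r$ define
\[
Y_i(v)=\max_{w:\ \hd(v,w)\le i\delta}\ \ \min_{a\text{ near ancestor of }w}\big(\Gamma(a)-\Gamma(v)+\beta\cdot\mathbf 1_{a\ne w}\big).
\]
Every $a$ in this formula has $d(a,v)\le2\tau$. Thus $Y_i(v)$ is a $\sqrt{2\tau}$-Lipschitz function of $g$, and its variance is at most $2\tau$.

The maximum of $\Gamma(a)-\Gamma(v)$ over the near ancestors $a$ of $v$ has expectation at most $\beta$. By symmetry this gives $\EE Y_0(v)\ge-\beta$. It also gives $\EE Y_r(v)\le2\beta$, because the top of a shortest path from $v$ to $w$ is a near ancestor of both.

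We have $Y_{i+1}(u)\ge Y_i(u)$ always, and $Y_{i+1}(u)\ge Y_i(v)+1$ for an arc from $u$ to $v$. Therefore
\[
\sum_v\mu(v)Y_{i+1}(v)\ge\sum_v\mu(v)Y_i(v)+|\pi|+\sum_v(\mathrm{in}(v)-\mathrm{out}(v))Y_i(v).
\]
The expectation of the last sum is a sum of covariances, so it is at least $-\sqrt{2\tau}$. Summing over $i<r$ gives $\EE|\pi|\le\sqrt{2\tau}+3\beta/r$. We choose a small constant $\tau$, and then $\delta=c/\sqrt{\log L}$ with a small constant $c$, so that $\EE|\pi|\le p/8$. After a constant expected number of trials we get a set serving a fraction $p/4$ of the pairs.

Finally we remove the distribution on pairs. Start with unit weights. In each of $R=\lceil32\log|U|/p\rceil$ rounds, find a set serving a fraction $p/4$ of the weight, and halve the weights of the served pairs. The final total weight is at most $|U|^2(1-p/8)^R$. Hence every pair is served in at least $pR/16$ rounds, and we output one of the $R$ sets uniformly at random.
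\end{proof}

A \emph{truncated exponential of scale $\mu$} is an exponential variable of mean $\mu$ conditioned to be at most $\mu\ln K$. We use these variables to avoid near ties in the following process.

A \emph{race} starts with an open interval. At most $2K$ numbers are then offered in order. Each is an upper bound $c-R$ or a lower bound $c+R$, where the numbers $c$ are fixed and the variables $R$ are independent truncated exponentials. After each offer the interval is intersected with the corresponding open half-line. The race stops when the interval becomes empty.

\begin{lemma}\label{lem:race}
Suppose that the initial interval has length $O(\mu\log K)$ and that all scales lie in $[\mu/2,2\mu]$. The probability that some offer is within $\delta$ of an endpoint of the current interval is $O(\delta\log K/\mu)$.
\end{lemma}

\begin{proof}
We may assume $\delta\le\mu$. Condition on the past, and consider an upper bound $c-R$ of scale $\mu'$ and a current endpoint $x$. Lower bounds are symmetric. Put $z=\max\{c-x-\delta,0\}$. Then
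\[
\PP(|c-R-x|\le\delta)=O(\delta/\mu)\,e^{-z/\mu'}
\qquad\text{and}\qquad
\PP(R\ge z+2\mu)\ge e^{-4}e^{-z/\mu'}-1/K .
\]
If $R\ge z+2\mu$, then $c-R\le x-\mu$, so the offer stops the race or shortens the interval by at least $\mu$. This can happen only $O(\log K)$ times. Summing over the offers proves the lemma.
\end{proof}

The next lemma turns a Lipschitz function into one that is piecewise a distance function from an ancestor.

\begin{lemma}\label{lem:cones}
Let $d$ be a metric on $U\subseteq V$. Let $f_0:U\to\mathbb R$ and $\eta:U\to[0,\infty)$ be $\frac12$-Lipschitz and $\frac1{100}$-Lipschitz, respectively, on comparable pairs. In polynomial time we can sample a function $f:U\to\mathbb R$ and, for each $v$ with $\eta(v)>0$, a label $(a,\kappa)$, where $a\in U$ is an ancestor of $v$ and $\kappa=\pm1$, such that:
\begin{enumerate}[label=(\alph*)]
\item $f$ is $1$-Lipschitz on comparable pairs and $|f-f_0|\le\eta$.
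\item On the nodes $v$ with label $(a,\kappa)$, the value $f(v)-\kappa d(v,a)$ is constant and $d(v,a)\le5\eta(v)$.
\item If $\eta(s)>0$ and $\delta>0$, then with probability at least $1-\rho\delta/\eta(s)$ all nodes $v$ with $\hd(s,v)\le\delta$ have the label of $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $a\in U$ draw independent $R_a,R'_a\in[\eta(a)/2,\eta(a)]$, each equal to $\eta(a)/2$ plus a truncated exponential of scale $\eta(a)/(2\ln K)$. They are zero if $\eta(a)=0$. Define the \emph{cones}
\[
\up_a(v)=f_0(a)-R_a+d(v,a),\qquad\lo_a(v)=f_0(a)+R'_a-d(v,a),
\]
and the map $C_a^v(y)=\min\{\up_a(v),\max\{\lo_a(v),y\}\}$. This map is constant when $\up_a(v)\le\lo_a(v)$, and in particular when $a=v$. If $a_1,\ldots,a_p=v$ are the ancestors of $v$ in $U$ from the top down, set
\[
f(v)=C^v_{a_1}\circ\cdots\circ C^v_{a_p}(0).
\]

Let $u$ be an ancestor of $v$. Since $C_u^u$ is constant, the expression defining $f(v)$ gives $f(u)$ when its cones are evaluated at $u$. All cones are $1$-Lipschitz, so $|f(u)-f(v)|\le d(u,v)$. For an ancestor $a$ of $v$, the assumptions give
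\begin{equation}\label{eq:cone}
\min\{\up_a(v)-f_0(v),\ f_0(v)-\lo_a(v)\}\ge0.49\,d(v,a)-\eta(v).
\end{equation}
The value $f(v)$ is at least the smallest upper cone and at most the largest lower cone. Together with \eqref{eq:cone} this proves (a).

Moreover, $f(v)$ is the value of one of the cones, and by \eqref{eq:cone} its center $a$ has $d(v,a)\le5\eta(v)$. If $\eta(v)>0$, this cone is almost surely unique. We take the label $(a,1)$ for $\up_a$ and $(a,-1)$ for $\lo_a$. This proves (b).

For (c), write $\eta=\eta(s)$ and assume $\delta\le\eta/\rho$. Run a race from the interval $(f_0(s)-2\eta,f_0(s)+2\eta)$. Offer $\up_a(s)$ and then $\lo_a(s)$ for each ancestor $a$ of $s$ with $d(s,a)\le7\eta$, from the top down. By \eqref{eq:cone}, the cones of the other ancestors would not affect the interval, even if moved by $\delta$. Composing the minima and maxima offered so far, and projecting the result onto the initial interval, gives the projection onto the current interval. So when an offer crosses the opposite endpoint and stops the race, that endpoint is $f(s)$. Here we use that $f(s)$ lies inside the initial interval.

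Let $\hd(s,v)\le\delta$, and let $a$ be the top of a shortest path from $s$ to $v$. At both $s$ and $v$ we have $\up_a-\lo_a\le2\delta-\eta(a)<0$. Hence $f(s)$ and $f(v)$ depend only on the ancestors of $a$. Since $|f(v)-f(s)|\le\delta$, the value $f(v)$ also lies inside the initial interval. It is therefore computed by the same race, with every offer moved by at most $\delta$. If no offer for $s$ comes within $2\delta$ of a current endpoint, all comparisons agree and the labels are equal. By Lemma \ref{lem:race} with $\mu=\eta/(2\ln K)$, this fails with probability $O(\delta\log^2K/\eta)\le\rho\delta/\eta$.
\end{proof}

\subsection{The SDP Relaxation}\label{sec:relaxation}

We encode a cut of a set $W$ by $X\in\{0,1\}^W$.

\begin{definition}
Let $\calJ$ be a family of subsets of $W$ that is closed under taking subsets. A \emph{$\calJ$-functional} is a linear functional $\pE$ on the span of the functions of $X$ that depend only on $I\cup\{u,v\}$, for $I\in\calJ$ and $u,v\in W$. It must satisfy the following for all such $I,u,v$:
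\begin{enumerate}[label=(\roman*)]
\item $\pE[P]\ge0$ for every function $P\ge0$ depending only on $I\cup\{u,v\}$.
\item For every $M\ge0$ depending only on $I$, the function $d_M(u,v)=\pE[M\,|X_u-X_v|]$ is a semimetric of negative type on $W$.
\end{enumerate}
\end{definition}

It suffices to impose these conditions for indicators of assignments. So they form a semidefinite program of size polynomial in $|W|$, $|\calJ|$ and $\max_{I\in\calJ}2^{|I|}$. Integration against any nonnegative measure on cuts is a $\calJ$-functional. Since $|X_v-X_a|=X_a+(1-2X_a)X_v$, we have
\begin{equation}\label{eq:key}
d_M(u,a)-d_M(v,a)=\pE\big[M(1-2X_a)(X_u-X_v)\big].
\end{equation}
This identity is what turns distance functions into reweightings.

Let $T=\lfloor\log n/\log K\rfloor$, and let $\calJ_0$ consist of all sets of at most $T$ ancestors of a common node. Our relaxation is the set of $\calJ_0$-functionals on $V$ with $\pE[1]=1$. It has polynomial size, since $|\calJ_0|\le n(K+1)^T\le n^3$ and $2^T\le n$. Further valid inequalities will be generated during the rounding.

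As is customary, we describe the algorithm in exact arithmetic and solve semidefinite programs exactly. Polynomially many bits suffice, because the uniform distribution on cuts is an interior point of these programs and can be mixed in with weight $2^{-|\calI|^{O(1)}}$. We assume this has been done. In particular, all distances between distinct nodes that occur below are at least $2^{-|\calI|^{O(1)}}$.

We will twice use the following consequence of the triangle inequality. If $\sigma$ is a uniform random sign and $Y$ is a random variable, then
\begin{equation}\label{eq:sign}
\EE[Y\mid\sigma]=a+\sigma b\quad\Longrightarrow\quad\EE|Y|\ge|b| .
\end{equation}

\subsection{The Perturbation of One Phase}\label{sec:perturbation}

We begin with sets of at most $K$ points. We need a random map to the line that is $1$-Lipschitz in every outcome and separates pairs at all scales. The procedure may instead discover that its input $d$ is not a nonnegative combination of cut metrics. We say that it \emph{rejects} if it outputs a homogeneous linear inequality that all cut metrics satisfy and $d$ violates.

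\begin{lemma}\label{lem:small}
Let $d$ be a negative type metric on a set $A$ with $|A|\le K$. There is a randomized polynomial-time procedure that outputs a $1$-Lipschitz function $g:A\to\mathbb R$, and may also reject, such that for all $s,t\in A$,
\[
\EE\big[|g(s)-g(t)|+d(s,t)\rej\big]\ge d(s,t)/\alpha_0,\qquad\text{where }\alpha_0=O(J^2\sqrt{\log K}).
\]
\end{lemma}

\begin{proof}
\textbf{Cells and levels.} Choose $j_0$ uniformly in $\{0,\ldots,3J-1\}$ and put $\Delta_j=2^{j_0}\rho^{-3j}$. The index $j$ runs from a value where $\Delta_j$ exceeds the diameter of $A$ to a value where $\Delta_j$ is below half the smallest distance. For each $j$, independently sample a partition of $A$ into sets of diameter at most $\Delta_j/\rho$ that splits any given ball of radius $\delta$ with probability $O(\rho\delta\log K/\Delta_j)$ \cite{Bartal}. Let $\calQ_j$ be the common refinement of the partitions with index at most $j$, starting from $\{A\}$. We call its parts \emph{cells} and fix a representative in each.

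Put $H_i=64^i$. If a cell $Q'\in\calQ_j$ has parent $Q\in\calQ_{j-1}$, its \emph{level} is the least $i\ge0$ with $|Q'|>2^{-H_i}|Q|$. Let $A_i(Q)$ be the set of representatives of the children of $Q$ of level at most $i$. Then $|A_i(Q)|<2^{H_i}$, and in particular $|A_0(Q)|\le1$. All levels are at most $i^*$, the least $i$ with $H_i>\log K$. Note that $i^*=O(J)$ and $H_{i^*}\le64\log K$.

A child of level $i\ge1$ has size at most $2^{-H_i/64}|Q|$. So every point lies in at most $\log K$ cells of positive level, and their levels $i$ satisfy
\begin{equation}\label{eq:budget}
\sum H_i\le64\log K .
\end{equation}

Let $\calJ$ contain the sets obtained as follows. Choose $v\in A$. For each cell containing $v$ that has positive level $i$ and parent $Q$, pick at most one point of $A_i(Q)$. These sets have at most $\log K$ elements, and $|\calJ|\le K^{65}$ by \eqref{eq:budget}. We look for a $\calJ$-functional $\pE$ on $A$ with $\pE|X_u-X_v|=d(u,v)$ for all $u,v$. The metrics admitting one form a convex cone that contains the cut metrics. So semidefinite programming finds either $\pE$ or a separating inequality. In the second case we reject and output $g=0$. In the rest of this proof, $\pE$ is the functional just found.

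\medskip\noindent\textbf{The process.} We maintain a function $g$ and a partition of $A$ into \emph{parts}. Before step $j$, each part $P$ lies in a cell of $\calQ_{j-1}$. It carries a function $\psi$ of $X$, depending only on a set in $\calJ$, such that
\begin{equation}\label{eq:inner}
g(u)-g(v)=\pE[\psi\,(X_u-X_v)]\qquad\text{for }u,v\in P .
\end{equation}
Initially $g=0$, $P=A$ and $\psi=0$. Step $j$ treats each part $P$ independently. Let $Q\in\calQ_{j-1}$ contain $P$, and write $\Delta=\Delta_j$, $A_i=A_i(Q)$ and $b_i=c_0\Delta/(24\sqrt{H_i})$. Note that $\Delta/\rho\le b_{i^*}$.

\begin{enumerate}[label=(\arabic*)]
\item Define $N(X)=1$ if $|\psi(X)|\le1$, and $N(X)=1/\log K$ otherwise. The metric $d'=d_N$ has negative type, and $d/\log K\le d'\le d$.
\item Choose $i$ uniformly in $\{1,\ldots,i^*\}$. Put $b=b_i$ and $\varepsilon=\frac1{80}\sqrt{H_i/\log K}\le\frac1{10}$.
\item Sample $Z\subseteq A_i$ by Lemma \ref{lem:zero}, with a path as the forest, $L=2^{H_i}$, metric $d'$ and scale $\Delta/4$. The distance guaranteed by that lemma is $6b$. Discard every $z\in Z$ with $d'(z,A_{i-1})\le5b$ or $d(z,A\setminus P)\le\rho\Delta$.
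\item For each remaining $z$, let $R_z\in[2b,4b]$ be $2b$ plus a truncated exponential of scale $2b/\ln K$. Put
\[
f(v)=\max\Big\{0,\ \max_z\big(R_z-d'(v,z)\big)\Big\}.
\]
Draw a uniform sign $\sigma$ and add $\sigma\varepsilon f$ to $g$.
\item Split $P$ according to the cells of $\calQ_j$ and to the term attaining the maximum in $f$. Where the term of $z$ attains it, replace $\psi$ by $\psi+\sigma\varepsilon N(2X_z-1)$. Where $f=0$, keep $\psi$.
\end{enumerate}

Suppose that $f(v)>0$. Then $d'(v,z)<4b$ for a remaining $z$, so $d(v,z)\le\rho\Delta/2$. It follows that
\begin{equation}\label{eq:support}
v\in P\quad\text{and}\quad d(v,A\setminus P)\ge\rho\Delta/2 .
\end{equation}
Also, the cell of $\calQ_j$ containing $v$ has level at least $i$. Otherwise its representative, which is within $\Delta/\rho\le b$ of $v$, would have caused $z$ to be discarded. Hence the new $\psi$ depends only on a set in $\calJ$. Equation \eqref{eq:inner} is preserved by \eqref{eq:key}.

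Along the history of any point, $\psi$ is updated at most $\log K$ times, and \eqref{eq:budget} gives $\sum\varepsilon^2\le1/100$ over these updates. Each update changes $\psi(X)$ by at most $1/10$, and by at most $1/(10\log K)$ while $|\psi(X)|>1$. Therefore $|\psi|\le2$ at all times.

\medskip\noindent\textbf{The Lipschitz bound.} The final parts are singletons. Consider the step that separates $u$ from $v$. Before it, $|g(u)-g(v)|\le2d(u,v)$ by \eqref{eq:inner}. The step itself adds at most $d(u,v)/10$. By \eqref{eq:support}, a later step $j$ changes $g(u)$ or $g(v)$ only if $\Delta_j\le2d(u,v)/\rho$, and then by at most $\Delta_j$. So the final function is $3$-Lipschitz, and we output $g/3$.

\medskip\noindent\textbf{The lower bound.} With probability $1/(3J)$ some $j$ satisfies $\Delta_j\le d(s,t)<2\Delta_j$. Assume this, and let $B$ be the $d$-ball of radius $\delta=3\rho\Delta_j$ around $s$. It lies in one cell of $\calQ_{j-1}$ except with probability $O(\log K/\rho)$. Fix cells for which it does. If the procedure rejects, the term $d(s,t)\rej$ gives what we need, so assume that it does not.

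At a step $j'<j$, regard the numbers $R_z-d'(s,z)$ as lower bounds in a race started from $(0,5b)$. If none comes within $2\delta$ of a current endpoint, the same term attains the maximum throughout $B$. By Lemma \ref{lem:race}, this fails with probability $O(\delta\log^2K/b)\le\rho\delta/\Delta_{j'}$. Summing over $j'$, the ball $B$ lies in one part $P$ before step $j$, except with probability $O(1/\rho)$.

Next consider the function $\psi$ of the part containing $s$. Averaged over its sign, an update increases $\pE[\psi^2|X_s-X_t|]$ by at most $\varepsilon^2d(s,t)$. So this quantity has expectation at most $d(s,t)/100$. It is an upper bound on $d(s,t)-d'(s,t)$, because $1-N\le\psi^2$. Hence $d'(s,t)\ge d(s,t)/2$ at step $j$, except with probability $1/50$.

Assume that both events occur. Let $i$ be the least index for which both $d'(s,A_i)$ and $d'(t,A_i)$ are at most $b_i$. It exists because $\Delta/\rho\le b_{i^*}$. It is positive because $|A_0|\le1$ and $d'(s,t)>2b_0$. Step $j$ chooses this $i$ with probability $1/i^*$, and we assume that it does.

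One of the two points has $d'$-distance more than $b_{i-1}=8b$ from $A_{i-1}$. Call it $x$, and call the other one $y$. Their nearest points $x',y'\in A_i$ satisfy $d'(x',y')\ge\Delta/2-2b\ge\Delta/4$. So with probability at least $c_0$ we have $x'\in Z$ and $d'(y',Z)\ge6b$. The point $x'$ is not discarded, since $d'(x',A_{i-1})>7b$ and $d(s,x')\le\rho\Delta$. Then $f(x)\ge b$ and $f(y)=0$, and so
\[
\varepsilon|f(s)-f(t)|\ge\varepsilon b=\Omega\big(d(s,t)/\sqrt{\log K}\big).
\]
Later steps add terms of conditional mean zero. The lemma now follows from \eqref{eq:sign}, as the events used have total probability $\Omega(1/J^2)$.
\end{proof}

We now extend this to a large set $U$ with a small subset $A$. Lemma \ref{lem:small} handles the pairs that are close to $A$ compared with their distance. Lemma \ref{lem:zero} handles $O(J)$ further scales. The function $m$ below limits how far each node may be moved.

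\begin{lemma}\label{lem:phase}
Let $d$ be a negative type metric on $U\subseteq V$, and let $m:U\to[0,\infty)$ be $1$-Lipschitz on comparable pairs. Let $A\subseteq U$ with $1\le|A|\le K$, and put $w(v)=\min\{m(v),d(v,A)\}$. There is a randomized polynomial-time procedure, which may also reject, that outputs a function $f_0$ on $U$ such that:
\begin{enumerate}[label=(\alph*)]
\item $f_0$ is $1$-Lipschitz on comparable pairs and $0\le f_0\le m$.
\item With probability at least $1/3$ we have $f_0=m$.
\item Let $s,t\in U$ and $\gamma=d(s,t)>0$. If $m(s)\ge\rho\gamma$, $m(s)/2\le m(t)\le2m(s)$ and $w(s)\le\rho^4\gamma$, then
\[
\EE\big[|f_0(s)-f_0(t)|+\gamma\rej\big]\ge\gamma/\alpha_1,\qquad\text{where }\alpha_1=O(J^2\sqrt{\log K}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For an integer $l$, let $\Lambda_l(x)$ be the distance from $x\ge0$ to the complement of $(2^{l-2},2^{l+3})$ in $\mathbb R$. Then $\Lambda_l$ is $1$-Lipschitz, $\Lambda_l(x)\le x$, and $\Lambda_l\ge2^{l-2}$ on $[2^{l-1},2^{l+2}]$. At most five of these functions are nonzero at any point. Declare each $l$ \emph{active} independently with probability $1/2$. We pick one of three options uniformly at random. Empty maxima are zero.

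The first option is $f_0=m$.

For the second, apply Lemma \ref{lem:small} to $A$ and extend $g$ to a $1$-Lipschitz function on $U$. Let $g_l(v)$ be the distance from $g(v)+\xi_l$ to $2^{l-1}\mathbb Z$, where $\xi_l$ is uniform in $[0,2^{l-1}]$. Put
\[
f_0(v)=\max_{l\text{ active}}\min\{g_l(v),\Lambda_l(m(v))\}.
\]

For the third, let $j^*=\lfloor\log\sqrt{\log K}\rfloor$. Choose $j=j^*$ with probability $1/2$, and otherwise choose an integer $j\in[-5J,j^*]$ uniformly. Sample $Z_l\subseteq U$ by Lemma \ref{lem:zero} at scale $2^{l+j}$, and put
\[
f_0(v)=\max_{l\text{ active}}\min\{\hd(v,Z_l),\Lambda_l(w(v))\}.
\]
Only $O(|U|)$ values of $l$ matter, and (a) and (b) are immediate. We prove (c) in two cases, assuming $\alpha_0\ge1$.

\medskip\noindent\textbf{Case 1.} Both $d(s,A)$ and $d(t,A)$ are at most $\gamma/(8\alpha_0)$. We use the second option. Applying Lemma \ref{lem:small} to the nearest points of $A$ gives
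\[
\EE\big[|g(s)-g(t)|+2\gamma\rej\big]\ge\gamma/(4\alpha_0).
\]
Let $2^l\le m(s)<2^{l+1}$. With probability at least $2^{-11}$, the index $l$ is active and the other indices that matter at $s$ or $t$ are not. In that case $f_0=g_l$ at both nodes. Since $|g(s)-g(t)|\le\gamma\le2^{l-3}$, with probability at least $1/2$ over $\xi_l$ we have $|g_l(s)-g_l(t)|=|g(s)-g(t)|$. This gives (c).

\medskip\noindent\textbf{Case 2.} Some $x\in\{s,t\}$ has $d(x,A)>\gamma/(8\alpha_0)$. Let $y$ be the other node. We use the third option. The assumptions give
\[
\gamma/(8\alpha_0)\le w(x)\le2w(s)+\gamma\le3\rho^4\gamma .
\]
Let $2^l\le w(x)<2^{l+1}$, and suppose that the chosen $j$ satisfies $2^{l+j}\le\gamma$. With constant probability, $l$ is active, the other indices that matter at $y$ are not, and $Z_l$ separates the pair as in Lemma \ref{lem:zero} with $y\in Z_l$. Then
\[
f_0(y)=0\qquad\text{and}\qquad f_0(x)\ge\min\big\{c_02^{l+j}/\sqrt{\log K},\ 2^{l-2}\big\}.
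\]
If $2^{l+j^*}\le\gamma$, the choice $j=j^*$ has probability at least $1/2$ and gives $f_0(x)=\Omega(2^l)=\Omega(\gamma/\alpha_0)$. Otherwise $j=\lfloor\log\gamma\rfloor-l$ lies in $[-5J,j^*]$. This choice has probability $\Omega(1/J)$ and gives $f_0(x)=\Omega(\gamma/\sqrt{\log K})$. Both bounds imply (c).
\end{proof}

\subsection{The Rounding Algorithm}\label{sec:rounding}

Let $\pE$ be a solution of the relaxation, and write $d_1(u,v)=\pE|X_u-X_v|$. The algorithm maintains a function $F:V\to\mathbb R$ and a collection of disjoint \emph{pieces}. A piece is a triple $(U,M,m)$, where $U\subseteq V$, the weight $M>0$ depends only on common ancestors of the nodes of $U$, and $m:U\to[0,\infty)$ is $1$-Lipschitz for $d_M$ on comparable pairs. The invariant is
\begin{equation}\label{eq:outer}
F(u)-F(v)=\pE[M(X_u-X_v)]\qquad\text{for }u,v\in U .
\end{equation}

For each piece we compute a \emph{net} $A\subseteq U$. Let $r(v)$ be the least radius for which the closed $d_M$-ball around $v$ contains at least $|U|/K$ nodes of $U$. Scan $U$ by increasing $r(v)$, and select $v$ if its ball in $U$ is disjoint from those selected before. Then $|A|\le K$ and $d_M(v,A)\le2r(v)$. So every ball around $v$ of radius less than $d_M(v,A)/2$ contains fewer than $|U|/K$ nodes of $U$.

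\begin{algorithm}[H]
\caption{Randomized Rounding}\label{alg:round}
\begin{algorithmic}[1]
\State Set $F(v)=\pE[X_v]$. The only piece of phase $0$ is $(V,1,m)$, with $m\equiv\rho$.
\For{$p=0,1,\ldots,T$, and independently for each piece $(U,M,m)$ of phase $p$}
\State Let $d=d_M$ on $U$. Compute the net $A$ and $w=\min\{m,d(\cdot,A)\}$.
\State Sample $f_0$ by Lemma \ref{lem:phase}.
\State Choose $\lambda\in\{\rho^{-1},\rho^{-7}\}$ uniformly and set $\eta=\lambda w$.
\State Apply Lemma \ref{lem:cones} to $f_0/2$ and $\eta$, obtaining $f$ and the labels.
\State Draw a uniform sign $\sigma$ and add $\sigma f/2$ to $F$ on $U$.
\For{each label $(a,\kappa)$ whose set $U'$ of nodes is non-empty}
\State Set $M'=M\cdot\big(1+\tfrac12\sigma\kappa(1-2X_a)\big)$ and $m'(v)=\tfrac12\min\{\eta(v),\hd(v,U\setminus U')\}$.
\State Make $(U',M',m')$ a piece of phase $p+1$.
\EndFor
\EndFor
\State Return $F$.
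\end{algorithmic}
\end{algorithm}

A node with $w(v)=0$ gets no label and belongs to no later piece. If a call to Lemma \ref{lem:phase} rejects, we record its inequality, say that the run \emph{rejects}, and continue.

We check that the algorithm is well defined. Lemma \ref{lem:cones}(b) and \eqref{eq:key} preserve \eqref{eq:outer}. We have $M/2\le M'\le3M/2$, so $m'$ is $1$-Lipschitz for $d_{M'}$ on comparable pairs. Two nodes $v,v'$ with the same label are within $5\eta(v)$ and $5\eta(v')$ of a common ancestor. Hence $\eta(v')\le1.2\,\eta(v)$ and
\[
d(v,v')\le11\eta(v)<d(v,A)/2 .
\]
So $|U'|<|U|/K$, and there are no pieces after phase $T$. In phase $p$ the weight $M$ depends on at most $p$ common ancestors, which form a set in $\calJ_0$, and $M\le2^T\le n$.

Finally, $|f|\le m/2+\eta\le m$ and $m'\le m/2$. Therefore, from the start of a phase onwards, the value $F(v)$ moves by at most the current $m(v)$ in total.

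For the analysis, let $M_p^s$ be the weight of the piece containing $s$ in phase $p$, kept fixed after the last such phase. The mean of $M'$ over $\sigma$ is $M$. So for every $t$ the sequence $d_{M_p^s}(s,t)$ is a martingale, even if we condition on all random choices of the current phase other than the signs.

\begin{lemma}\label{lem:cost}
For every edge $\{u,v\}\in E_G$ we have $\EE|F(u)-F(v)|\le3d_1(u,v)$.
\end{lemma}

\begin{proof}
Consider the last phase in which $u$ and $v$ lie in the same piece $(U,M,m)$, and put $\gamma=d_M(u,v)$. At its start, $|F(u)-F(v)|\le\gamma$ by \eqref{eq:outer}. The nodes are comparable, so the phase adds at most $\gamma/2$. If $u$ belongs to a new piece $U'$, then $v\notin U'$ and $m'(u)\le\gamma/2$. Thus $F(u)$ later moves by at most $\gamma/2$, and the same holds for $v$. In the end $|F(u)-F(v)|\le3\gamma$.

Whether a phase is the last common one is decided before its signs are drawn. The martingale property therefore gives $\EE\gamma=d_1(u,v)$.
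\end{proof}

\begin{lemma}\label{lem:demand}
There is $\alpha=O(J^2\sqrt{\log K})$ such that, for all distinct $s,t\in V$,
\[
\EE|F(s)-F(t)|+n\,\PP(\text{the run rejects})\ge d_1(s,t)/\alpha .
\]
\end{lemma}

\begin{proof}
We follow the pieces containing $s$. Let $\gamma_p=d_{M^s_p}(s,t)$. Let $m_p$, $w_p$ and $\lambda_p$ be the values of $m(s)$, $w(s)$ and $\lambda$ in phase $p$, and put $y_p=w_p/\gamma_p$. Let $\tau$ be the first phase with $y_\tau\le\rho^4$. It exists because $w(s)=0$ in the last phase of $s$. Let $\calG$ be the event that $m_\tau\ge\rho\gamma_\tau$. We first show that
\begin{equation}\label{eq:survive}
\EE[\gamma_\tau\mathbf 1_{\calG}]\ge2^{-7}\gamma_0 .
\end{equation}

Let $\PP^*$ be the probability measure with density $\gamma_T/\gamma_0$. By the martingale property, the left side of \eqref{eq:survive} equals $\gamma_0\PP^*(\calG)$. Moreover, under $\PP^*$ the random choices of a phase other than the signs keep their law given the past.

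For $p<\tau$ we have $m_{p+1}\le\lambda_pw_p/2$ and $\gamma_p/2\le\gamma_{p+1}\le3\gamma_p/2$. In particular,
\begin{equation}\label{eq:decay}
y_{p+1}\le\lambda_py_p\le y_p/\rho .
\end{equation}
Call a phase $p<\tau$ \emph{safe} if $\lambda_py_p\ge\rho^3$. It is always safe if $y_p\ge\rho^{10}$, and otherwise it is safe if $\lambda_p=\rho^{-1}$. By \eqref{eq:decay}, at most six phases have $\rho^4<y_p<\rho^{10}$. So all phases before $\tau$ are safe with $\PP^*$-probability at least $2^{-6}$.

In a safe phase, apply Lemma \ref{lem:cones}(c) with $\delta=3\rho\gamma_p\le\eta(s)$. Except with probability $3\rho^2/(\lambda_py_p)$, we get $m_{p+1}\ge\delta/2\ge\rho\gamma_{p+1}$. By \eqref{eq:decay}, the numbers $\lambda_py_p$ decrease by a factor of at least $\rho$ per phase. So these error probabilities sum to at most $6/\rho$ over the safe phases of any run. We also have $m_0=\rho\ge\rho\gamma_0$. Hence $\PP^*(\calG)\ge2^{-6}-6/\rho$, which proves \eqref{eq:survive}.

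Now condition on the history up to the start of phase $\tau$, and suppose that $\calG$ holds. Let $(U,M,m)$ be the piece of $s$, and put $\gamma=\gamma_\tau$. If $t\notin U$, set $m(t)=f(t)=0$. We claim that
\begin{equation}\label{eq:gain}
\EE\big[|f(s)-f(t)|+\gamma\rej\big]=\Omega(\gamma/\alpha_1).
\end{equation}

Suppose first that $m(t)\notin[m(s)/2,2m(s)]$, which includes the case $t\notin U$. Put $\bar m=\max\{m(s),m(t)\}\ge\rho\gamma$. With probability at least $1/3$ we have $f_0=m$, and then Lemma \ref{lem:cones}(a) gives
\[
|f(s)-f(t)|\ge\bar m/4-2\bar m/\rho\ge\gamma .
\]

Otherwise Lemma \ref{lem:phase}(c) applies. With probability $1/2$, independently of $f_0$, we have $\lambda=\rho^{-7}$. Then
\[
\eta(s)+\eta(t)\le\rho^{-7}(3w(s)+\gamma)\le4\gamma/\rho^3,
\]
so $|f(s)-f(t)|\ge|f_0(s)-f_0(t)|/2-4\gamma/\rho^3$. Since $\alpha_1\le\rho$, the error term is negligible and \eqref{eq:gain} follows.

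Condition further on all choices of phase $\tau$ other than the sign of $U$. Later phases add terms of conditional mean zero. By \eqref{eq:sign}, the final value of $|F(s)-F(t)|$ has conditional expectation at least $|f(s)-f(t)|/2$. We conclude by combining this with \eqref{eq:survive}, \eqref{eq:gain} and $\gamma_\tau\le n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:depth}]
We may assume that $K$ is at most the larger of $n$ and an absolute constant. Let $S^*$ be an optimal cut. If it has capacity zero, then some connected component of $G$ is optimal, so assume that it does not. By trying polynomially many powers of two, we may assume that we know $c$ and $q$ such that $S^*$ has capacity in $(c/4,c/2]$ and separates demand in $[2q,4q)$. Then $c/q\le16\phi(S^*)$. Let $E'$ be the set of demand edges with demand at most $4q$. It contains all those separated by $S^*$. We add to the relaxation the constraints
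\begin{equation}\label{eq:guess}
\sum_{e\in E_G}\capac(e)d_1(e)\le c,\qquad\sum_{e\in E'}\dem(e)d_1(e)\ge q .
\end{equation}

Suppose that $\pE$ satisfies the relaxation and \eqref{eq:guess}. For the output $F$ of Algorithm \ref{alg:round}, put
\[
\mathcal C=\sum_{\{u,v\}\in E_G}\capac(uv)\,|F(u)-F(v)|,\qquad
\mathcal D=\sum_{\{s,t\}\in E'}\dem(st)\,|F(s)-F(t)| .
\]
We claim that, with probability $n^{-O(1)}$, the run rejects or has $\mathcal C<12\alpha(c/q)\mathcal D$. We may assume that it rejects with probability less than $1/(4\alpha n^3)$. The total demand of $E'$ is at most $2n^2q$, so Lemma \ref{lem:demand} gives $\EE\mathcal D\ge q/(2\alpha)$. Lemma \ref{lem:cost} gives $\EE\mathcal C\le3c$. Therefore the variable
\[
Y=\mathcal D-\frac{q\,\mathcal C}{12\alpha c}
\]
has mean at least $q/(4\alpha)$. All values of $F$ lie in $[-\rho,1+\rho]$, so $Y\le2n^2q(1+2\rho)$. Hence $Y>0$ with probability $n^{-O(1)}$, which proves the claim.

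If $Y>0$, then by averaging over $\theta$ one of the sets $\{v:F(v)>\theta\}$ has sparsity at most $\mathcal C/\mathcal D\le192\alpha\,\phi(S^*)$. If the run rejects in a piece of weight $M$, we obtain coefficients $z_{uv}$ such that $\sum z_{uv}|X_u-X_v|\ge0$ for every cut, while $\sum z_{uv}d_M(u,v)<0$. So the inequality
\[
\pE\Big[M\sum z_{uv}|X_u-X_v|\Big]\ge0
\]
holds for every probability distribution on cuts and fails for the current solution. Thus polynomially many runs yield, with high probability, either a good cut or a separating inequality.

We use this as a separation oracle in the ellipsoid method \cite{GLS}. The variables are the values of $\pE$ on the non-constant multilinear monomials in its domain. All inequalities produced, including those of the relaxation, are valid for the moment vectors of the probability distributions on cuts that satisfy \eqref{eq:guess}. These vectors contain a ball of radius $2^{-|\calI|^{O(1)}}$. Indeed, $S^*$ satisfies \eqref{eq:guess} with slack, so we can mix it with an exponentially small amount of the uniform distribution and then perturb the Fourier coefficients of the latter. Hence the oracle cannot return inequalities for more than polynomially many iterations, and it must find a good cut. We output the best cut over all choices of $c$ and $q$.
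\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Compute a tree decomposition of width $k'=O(k\sqrt{\log k})$ by Lemma \ref{lem:known}(a). If $\log n\ge(k')^2$, the constant-factor algorithm of Lemma \ref{lem:known}(b) runs in polynomial time. Otherwise we obtain an elimination forest of depth $O(k'\log n)=k^{O(1)}$ and apply Theorem \ref{thm:depth}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:minor}]
We may assume that $G$ is connected. Le \cite[Theorem 2]{Le} proves the following for fixed $h$. Given a $K_h$-minor-free graph $G$ with edge lengths $\ell$, one can sample in polynomial time a weighted graph $G'$ on the same node set, of treewidth $O_h(\log n)$, such that $d_{G'}\ge d_G$ always and $\EE\,d_{G'}(u,v)\le\frac32d_G(u,v)$ for all $u,v$.

Route each edge of $G$, with its capacity, along a shortest path of $G'$. Give each edge of $G'$ the total capacity routed through it. Then route each edge of $G'$, with that capacity, along a shortest path of $G$, and let $\mathsf{load}(e)$ be the resulting load of $e\in E_G$. For every $S$, the capacity of $S$ in $G'$ is at least its capacity in $G$ and at most $\sum_{e\in\delta_G(S)}\mathsf{load}(e)$. Moreover,
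\[
\EE\sum_{e\in E_G}\ell(e)\,\mathsf{load}(e)\le\frac32\sum_{e\in E_G}\ell(e)\capac(e).
\]
This holds for every choice of $\ell$. So the multiplicative weights conversion from stretch to congestion \cite{Racke,AF} gives, in polynomial time, a convex combination of polynomially many such graphs in which every $e\in E_G$ has average load $O(\capac(e))$. In one of these graphs, the optimal cut of $G$ has its capacity multiplied by only $O(1)$. We apply Theorem \ref{thm:main} to each of them, with the original demands, and return the cut that is best in $G$.
\end{proof}

\end{document}
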